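\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Bl}{\mathbb{B}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\title{Stagnation and Extreme Waves in Stratified Periodic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study periodic traveling gravity waves in stably stratified water over a flat bed. Under a condition that is necessary and sufficient when the density is constant, we construct a curve of waves that leaves a laminar flow and tends to horizontal stagnation, with no other alternative. The curve ends in a limiting wave whose surface is not flat. If the Bernoulli function is nonpositive, and either the waves are short or the stratification is weak, the limit is an extreme wave with a corner of $120^\circ$ at each crest.
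\end{abstract}

\section{Introduction}

In water of variable density, gravity acts on every streamline and not only on the free surface. This generates vorticity, and it spoils the comparison principles on which the theory of large homogeneous waves is built. Walsh \cite{W} constructed a global continuum of stratified periodic waves, but left three possibilities for its behavior: it approaches stagnation, its velocity becomes unbounded, or it returns to a laminar flow. In this paper we reduce these to the first, weaken the hypothesis, and describe the wave at the end of the family.

We work in a frame that moves with the wave speed $c>0$. The fluid occupies $D=\{-d<y<\eta(x)\}$ and has free surface $S=\{y=\eta(x)\}$. Its velocity $(u,v)$, density $\rho>0$ and pressure $P$, measured from the atmospheric value, are $L$-periodic in $x$ and satisfy
\begin{equation}\label{euler}
\left\{\begin{aligned}
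&u_x+v_y=0,\qquad (u-c)\rho_x+v\rho_y=0 &&\text{in } D,\\
&\rho\big((u-c)u_x+vu_y\big)=-P_x,\qquad \rho\big((u-c)v_x+vv_y\big)=-P_y-g\rho &&\text{in } D,\\
&v=(u-c)\eta',\qquad P=0 &&\text{on } S,\\
&v=0 &&\text{on } y=-d.
\end{aligned}\right.
\end{equation}
As in \cite{W}, the profile $\eta$ has mean zero, the depth $d$ is an unknown, and $u<c$ in $\overline D$.

The pseudo-stream function $\psi$ is defined by $\psi_x=-\sqrt\rho\,v$, $\psi_y=\sqrt\rho\,(u-c)$ and $\psi|_S=0$. On the bed it equals $-p_0$, where $p_0<0$ is the pseudo-mass flux. The density and the energy $E=P+\frac12|\nabla\psi|^2+g\rho y$ are constant on streamlines. We prescribe them through the streamline density function and the Bernoulli function:
\[
\rho=\rho(-\psi),\qquad \frac{dE}{d\psi}=-\beta(\psi).
\]
The sign of $\beta$ is the one in the height equation of \cite{W}. Problem \eqref{euler} then becomes
\begin{equation}\label{yih}
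\left\{\begin{aligned}
&\Delta\psi+\beta(\psi)-gy\rho'(-\psi)=0 &&\text{in } D,\\
&\psi=0,\qquad |\nabla\psi|^2+2g\rho(0)y=\lambda &&\text{on } S,\\
&\psi=-p_0 &&\text{on } y=-d.
\end{aligned}\right.
\end{equation}
The unknown constant $\lambda$ is the mean in $x$ of $|\nabla\psi|^2$ on the surface. The head $Q$ of \cite{W} equals $\lambda+2g\rho(0)d$.

A solution is \emph{laminar} if it does not depend on $x$. It is a \emph{monotone wave} if $u,\rho,\eta$ are even in $x$, $v$ is odd, and $v>0$ for $0<x<L/2$, $-d<y\le\eta(x)$. In that case $\eta'<0$ on $(0,L/2)$. We write $\eta_+=\eta(0)$ and $\eta_-=\eta(L/2)$, and call $\eta_+-\eta_-$ the \emph{wave height}. Put
\[
k=\frac{2\pi}{L},\qquad B(p)=\int_0^p\beta(-s)\,ds,\qquad B_{\min}=\min_{[p_0,0]}B,\qquad a_*=\sqrt{2B-2B_{\min}} .
\]
The explicit form of our hypothesis is that
\begin{equation}\label{size}
\int_{p_0}^0\Big(a_*^3\,\phi'^2+(k^2a_*+g\rho')^+\phi^2\Big)dp<g\rho(0)\,\phi(0)^2\qquad\text{for some Lipschitz function }\phi .
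\end{equation}

\begin{theorem}\label{main}
Fix $c>0$, $L>0$, $p_0<0$ and $\alpha\in(0,1)$. Let $\beta\in C^{1+\alpha}([0,|p_0|])$, and let $\rho\in C^{2+\alpha}([p_0,0])$ be positive and nonincreasing. Assume \eqref{size}, or more generally condition \textup{(S)} of Definition~\ref{defS}. Then there is a continuous curve $\mathcal C=\{(u,v,\rho,\eta)(t):t\ge0\}$ of solutions of \eqref{euler} with these data, with $u<c$, $u,v,\rho\in C^{2+\alpha}(\overline D)$ and $\eta\in C^{3+\alpha}(\R)$, such that:
\begin{enumerate}
\item the solution at $t=0$ is laminar, and every other one is a monotone wave;
\item $\max u(t)\to c$ as $t\to\infty$;
\item $\lambda(t)$ stays in a compact subset of $(0,\infty)$, the wave height is bounded, and its lower limit as $t\to\infty$ is positive;
\item if $\rho'<0$ on $[p_0,0]$, or if $\beta\le0$, the depth and the velocity are bounded along $\mathcal C$.
\end{enumerate}
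When $\rho$ is constant, \eqref{size} is also necessary for the existence of a curve with property \textup{(i)}.
\end{theorem}

Continuity of $\mathcal C$ refers to the fixed domain of \S\ref{s:ref}. To describe the end of the curve we need a slightly larger class of solutions. A \emph{limiting wave} consists of $\lambda>0$, a depth $d\in(0,\infty]$, an even $L$-periodic curve $S$ of mean level zero that is nonincreasing from $x=0$ to $x=L/2$, and a function $\psi\in C^1(\overline D)\cap C^2(D)$ with $\psi_y\le0$ that satisfies \eqref{yih} pointwise. Here $D$ is the region between $S$ and $y=-d$. Vertical tangents to $S$ are allowed, and the condition on the bed is omitted if $d=\infty$. Waves \emph{converge} to a limiting wave if $\lambda_n\to\lambda$, $d_n\to d$, $S_n\to S$ in the Hausdorff distance, and $(\psi_n,\nabla\psi_n)(z_n)\to(\psi,\nabla\psi)(z)$ whenever $z_n\in\overline{D_n}$ tends to $z$.

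\begin{theorem}\label{limit}
In Theorem~\ref{main}, every sequence $t_n\to\infty$ has a subsequence along which the waves converge to a limiting wave with the following properties.
\begin{enumerate}
\item The surface $S$ is not flat.
\item If $d<\infty$, then $u=c$ at some point of $\overline D$.
\item Either $S$ is a $C^1$ curve on which $\nabla\psi\ne0$, or the crests are stagnation points. In the second case $S$ is $C^1$ elsewhere and has a corner of $120^\circ$ at each crest: $y=\eta_+-|x|/\sqrt3+o(|x|)$ on $S$ as $x\to0$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{extreme}
Let $\beta$ and $\rho$ be of the class in Theorem~\ref{main}, and suppose that one of the following holds.
\begin{enumerate}
\item[\textup{(a)}] $\beta\le0$ and $L\le L_0$, where $L_0>0$ depends on $g,p_0,\beta,\rho$.
\item[\textup{(b)}] $\beta\le\epsilon$ and $\rho'\ge-\epsilon$, where $\epsilon>0$ depends only on $g,L,p_0$ and upper bounds for $1/\rho(0)$, $\|\beta\|_{C^1}$ and $\|\rho\|_{C^2}$.
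\end{enumerate}
Then \textup{(S)} holds, and every limiting wave in Theorem~\ref{limit} is an extreme Stokes wave. That is, its depth is finite, its surface is a graph, each crest is a stagnation point with a corner of $120^\circ$, and $u<c$ at every other point of $\overline D$.
\end{theorem}

Let us comment on the hypotheses. For constant density, \eqref{size} is equivalent to the necessary and sufficient condition of Constantin and Strauss \cite{CS}. Since $\rho'\le0$, stratification only makes it easier to satisfy. So their condition for homogeneous water of density $\rho(0)$ suffices for \emph{every} stable stratification. Taking $\phi=1$ shows that \eqref{size} holds for arbitrary $\beta$ and $\rho$ once $L$ is large, and for arbitrary $L$ once $-g\rho'\ge k^2a_*$. If $\beta\le0$, then $a_*^2\le C|p|$, and the choice $\phi=(1+p/\delta)^+$ with $\delta$ small shows that \eqref{size} holds for all $L$ and $\rho$. It is also implied by condition (L-B) of \cite{W}; see the remark in \S\ref{s:lam}. The statement in \cite{W} asks only for $\rho\in C^{1+\alpha}$, but its conclusion that $u$, $v$ and the density are $C^{2+\alpha}$ forces the regularity assumed here.

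Our estimates also prove the conjecture that closes \cite{W}. By Theorem~\ref{bounds}, along any sequence of monotone waves with fixed data, $\min u\to-\infty$ implies $\max u\to c$, and the fluid layer cannot pinch off.

Three questions remain open. We do not claim that (S) is necessary when the density varies. Outside the cases of Theorem~\ref{main}(iv) and Theorem~\ref{extreme}, we do not exclude a limit of infinite depth. Outside Theorem~\ref{extreme}, we do not locate the point where $u=c$.

We turn to the history of the problem. Small stratified periodic waves go back to Dubreil-Jacotin \cite{DJ}. Constantin and Strauss \cite{CS} obtained homogeneous rotational waves approaching horizontal stagnation, and \cite{W} adapted their method to variable density. Later work on periodic stratified waves treats singular density gradients \cite{EKLM}, critical layers \cite{H}, variable period \cite{K2} and a density jump \cite{FMW1}. Closed bifurcation loops do occur in a related two-layer problem \cite{FMW2}. For stratified \emph{solitary} waves, Chen, Walsh and Wheeler \cite{CWW} proved that horizontal stagnation is always approached.

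For irrotational homogeneous waves, the existence of an extreme wave and the $120^\circ$ corner are classical \cite{T,AFT,Pl}. With vorticity, Varvaruca \cite{V} took limits along the continuum of \cite{CS}, but could not rule out a laminar limit. Kozlov and Lokharu \cite{KL} avoided that difficulty by fixing the Bernoulli constant and letting the period vary. For favorable vorticity they obtained solitary waves, or highest waves whose crest is either a Stokes corner or flat. The local alternatives at a stagnation point are analyzed in \cite{V,VW2,DY}, and \cite{Wa} constructs extreme waves in an annular model with constant vorticity. We know of no earlier existence theorem for extreme waves of variable density. Even for constant density, Theorem~\ref{limit}(i) settles the question of a laminar limit at fixed period and flux, raised in \cite{V,KL}, for the curve $\mathcal C$.

Our main tool is an inequality expressing that a monotone wave is a stable critical point on half a period. The principle behind it is standard for elliptic equations, and the linearization at stratified waves is studied in \cite{K1}. We use the inequality three times: to bound $\lambda$ from below, to exclude a flat crest, and to exclude a laminar limit. Several other devices are borrowed. These are the comparison of crest and trough with laminar flows \cite{KN}, the flow force \cite{BL}, the use of analyticity to obtain paths \cite{Da}, the Weiss formula \cite{We,VW1,VW2}, and maximum principles for the pressure \cite{V,CWW,KL}.

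In \S\ref{s:ref} we fix the domain and derive the stability inequality. Laminar flows and condition (S) occupy \S\ref{s:lam}. In \S\ref{s:bounds} we prove bounds valid for all monotone waves, and in \S\ref{s:glob} we construct the curve by a parity argument in which the wave height is the parameter. Limiting waves are analyzed in \S\ref{s:lim}, and the stagnation point is located in \S\ref{s:loc}. The three theorems are assembled in \S\ref{s:main}.

\section{Reformulation of the Problem}\label{s:ref}

Throughout the paper we abbreviate
\begin{gather*}
m=|p_0|,\qquad \rho_0=\rho(0),\qquad \rho_b=\rho(p_0),\qquad N=-g\rho'\ge0,\qquad y_*=\frac{\lambda}{2g\rho_0},\\
U=-\psi_y=\sqrt\rho\,(c-u),\qquad \omega=\beta(\psi)+yN(-\psi),\qquad G=2g\rho_0(y_*-y).
\end{gather*}
Thus $\Delta\psi=-\omega$ and $0\le\psi\le m$ in $D$, while $|\nabla\psi|^2=G$ on $S$. In particular $\eta<y_*$. Note also that $g\rho_0+\int_{p_0}^0N\,dp=g\rho_b$. The pressure is
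\begin{equation}\label{press}
P=\tfrac12\lambda+B(-\psi)-\tfrac12|\nabla\psi|^2-g\rho y,
\end{equation}
and the momentum equations read
\begin{equation}\label{mom}
P_x=\psi_x\psi_{yy}-\psi_y\psi_{xy},\qquad P_y=\psi_y\psi_{xx}-\psi_x\psi_{xy}-g\rho .
\end{equation}

The letters $C$ and $\kappa$ denote large and small positive constants that may change from line to line. Unless we say otherwise, they depend only on $g$, $p_0$ and upper bounds for $L$, $1/\rho_0$, $\|\beta\|_{C^1}$ and $\|\rho\|_{C^2}$.

We use the coordinates $q=x$, $p=-\psi$ on the strip $R=\R\times(p_0,0)$, whose top is $T=\{p=0\}$. The unknown is $h(q,p)=y$, the height above the mean level rather than above the bed. Then $U=1/h_p$ and $\psi_x=h_q/h_p$. With $f(\xi)=(1+\xi_1^2)/(2\xi_2)$, the height equation is $\mathcal F(h,\lambda)=0$, where
\begin{equation}\label{height}
\mathcal F(h,\lambda)=\Big(\dv f'(\nabla h)+\beta(-p)+Nh,\ \ \Big[\frac{1+h_q^2}{2h_p^2}+g\rho_0h-\frac\lambda2\Big]_{T}\Big).
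\end{equation}
For $h_p>0$ it is equivalent to \eqref{euler} \cite[Lemma 2.1]{W}. We take $h$ in the space $X$ of even, $L$-periodic functions in $C^{3+\alpha}(\overline R)$ that are constant on $p=p_0$ and have mean zero on $T$. The constant is $-d$. The target space $Y$ consists of the even periodic elements of $C^{1+\alpha}(\overline R)\times C^{2+\alpha}(T)$.

The map $\mathcal F$ is real analytic on $\{h_p>0\}$, and
\[
\mathcal F_h(h)w=\Big(\dv\big(f''(\nabla h)\nabla w\big)+Nw,\ \ \big[g\rho_0w-e_2\cdot f''(\nabla h)\nabla w\big]_T\Big).
\]
The matrix $f''$ is positive definite. Subtracting $w|_{p=p_0}$ from $w$ turns $\mathcal F_h$ into a rank one perturbation of an elliptic problem with a Dirichlet and an oblique boundary condition. Hence $\mathcal F_h:X\to Y$ is Fredholm of index zero.

Let $\Omega=(0,L/2)\times(p_0,0)$. On the functions in $H^1(\Omega)$ that vanish on the bottom and the lateral sides, consider the form
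\[
\mathcal Q_h(w)=\iint_\Omega\Big(f''(\nabla h)\nabla w\cdot\nabla w-Nw^2\Big)dq\,dp-g\rho_0\int_0^{L/2}w(q,0)^2dq .
\]
We use the following standard facts about its eigenvalues $\nu_1(h)<\nu_2(h)\le\cdots$ in $L^2(\Omega)$. They depend continuously on $h\in C^1$. The first is simple, and it is the only one with an eigenfunction of one sign. By the strong maximum principle and Hopf's lemma, that eigenfunction does not vanish in $\Omega$ or on its open top side. Finally, $0$ is an eigenvalue exactly when $\mathcal F_h(h)w=0$ has a nonzero, odd, periodic solution vanishing on $p=p_0$, and such solutions lie in $C^{3+\alpha}(\overline R)$.

\begin{lemma}[Stability]\label{stab}
A monotone wave has $\nu_1(h)=0$. Consequently, if $D^+=D\cap\{0<x<L/2\}$ and $\varphi$ is a Lipschitz function vanishing on the bed and on the lateral sides of $D^+$, then
\begin{equation}\label{stabineq}
\iint_{D^+}\Big(U^2|\nabla\varphi|^2-N(-\psi)\,U\varphi^2\Big)dx\,dy\ \ge\ g\rho_0\int_0^{L/2}\varphi(x,\eta(x))^2dx .
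\end{equation}
\end{lemma}

\begin{proof}
Differentiating \eqref{height} in $q$ shows that $-h_q>0$ is an eigenfunction with eigenvalue $0$. Hence $\mathcal Q_h\ge0$. If $w(q,p)=\varphi(x,y)$, then
\[
f''(\nabla h)\nabla w\cdot\nabla w=\frac1{h_p}\Big(w_q-\frac{h_q}{h_p}w_p\Big)^2+\frac{w_p^2}{h_p^3}=U|\nabla\varphi|^2,
\]
and $dq\,dp=U\,dx\,dy$.
\end{proof}

\begin{lemma}[Compactness]\label{compact}
A set of solutions of \eqref{height} on which $h_p$, $1/h_p$ and $h_q$ are uniformly bounded is precompact in $X\times\R$.
\end{lemma}

\begin{proof}
Both $h$ and $\lambda$ are bounded, because $h$ has a zero on $T$. The function $h_q$ is a bounded solution of a uniformly elliptic equation in divergence form, with a conormal condition on $T$ and a Dirichlet condition on the bed. The De Giorgi--Nash estimate \cite{GT,Li} bounds it in $C^\theta(\overline R)$ for some $\theta\in(0,\alpha]$. So $\eta$ is bounded in $C^{1+\theta}$. Since $\Delta\psi$ is bounded and $\psi$ is constant on each boundary component, $\psi$ is bounded in $C^{1+\theta}$ \cite[\S8.11]{GT}, and hence so is $h$.

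Now alternate two steps: apply the Schauder estimates to $h_q$, and solve \eqref{height} for $h_{pp}$. This bounds $h$ in $C^{2+\theta}$, then in $C^{3+\theta}$, and then in $C^{3+\alpha}$. The difference of two solutions satisfies a linear oblique derivative problem with controlled coefficients. Therefore $\|h-\tilde h\|_{C^{3+\alpha}}$ is at most a constant times $\|h-\tilde h\|_{C^0}+|\lambda-\tilde\lambda|$, and precompactness follows.
\end{proof}

\section{Laminar Flows}\label{s:lam}

A laminar solution $H(p;\lambda)$, with $a=1/H_p$, solves the initial value problem $H(0)=0$, $a(0)^2=\lambda$, $(a^2/2)'=\beta(-p)+NH$. Equivalently,
\begin{equation}\label{lam}
a(p)^2=\lambda+2B(p)+2\int_p^0N|H|\,dr,\qquad H(p)=-\int_p^0\frac{dr}{a}.
\end{equation}
For $\lambda>0$, let $I_\lambda\subset[p_0,0]$ be the maximal interval of existence with $a>0$. We call $\lambda$ \emph{admissible} if $I_\lambda=[p_0,0]$. Otherwise $I_\lambda=(p_\lambda,0]$ with $p_\lambda\ge p_0$, and we call $\lambda$ \emph{stagnant}. The admissible values form an open set. We do not assume that this set is connected.

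Let $\lambda$ be stagnant. The integral in the formula for $a^2$ is monotone in $p$, so $a$ has a limit in $[0,\infty]$ as $p\downarrow p_\lambda$. If this limit were nonzero, $H$ and then $a$ would be bounded, and the solution would extend. So the limit is zero. Comparing \eqref{lam} at $p$ and at $p_\lambda$, we find
\begin{equation}\label{stagn}
\lambda\le-2B_{\min},\qquad a(p)^2\le2B(p)-2B(p_\lambda)\le\min\{a_*(p)^2,\ C(p-p_\lambda)\}.
\end{equation}

For every $\lambda>0$ define
\[
\mu(\lambda)=\inf_\phi\ \frac{\int_{I_\lambda}(a^3\phi'^2-N\phi^2)\,dp-g\rho_0\phi(0)^2}{\int_{I_\lambda}a\phi^2\,dp}\ \in[-\infty,\infty),
\]
where $\phi\not\equiv0$ is Lipschitz and vanishes near the lower end of $I_\lambda$. By continuous dependence in \eqref{lam}, $\mu$ is upper semicontinuous. On the admissible set it is the lowest eigenvalue of a regular Sturm--Liouville problem, so it is simple and smooth in $\lambda$. Expanding in the functions $\sin jkq$ shows that, for admissible $\lambda$,
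\begin{equation}\label{numu}
\nu_1(H(\cdot;\lambda))=0\quad\Longleftrightarrow\quad\mu(\lambda)=-k^2 .
\end{equation}

\begin{definition}\label{defS}
Condition (S) holds if $\mu(\lambda)<-k^2$ for every stagnant $\lambda>0$.
\end{definition}

\begin{lemma}[Sufficiency]\label{suff}
Inequality \eqref{size} implies \textup{(S)}.
\end{lemma}

\begin{proof}
Let $\lambda$ be stagnant and take $\phi$ from \eqref{size}. Since $a\le a_*$,
\[
\int_{I_\lambda}\big(a^3\phi'^2+(k^2a-N)\phi^2\big)dp<g\rho_0\phi(0)^2 .
\]
Multiply $\phi$ by a cutoff $\chi$ that rises linearly from $0$ at $p_\lambda+\delta$ to $1$ at $p_\lambda+2\delta$. By \eqref{stagn}, $\int a^3\chi'^2\,dp\le C\delta^{1/2}$. So the strict inequality holds for $\chi\phi$ when $\delta$ is small.
\end{proof}

\begin{remark}
Condition (L-B) of \cite{W}, where $k=1$, asks that $\mu(\lambda)<-1$ for some $\lambda\ge-2B_{\min}+\epsilon_0$. In the 2008 arXiv version, $\epsilon_0$ is the maximum of four numbers, the last being $(8gm\rho_0)^{2/3}$. That entry gives $a^3\ge8gm\rho_0$, hence $\int a^3\phi'^2\,dp\ge8g\rho_0\phi(0)^2$, so (L-B) as printed cannot hold. It becomes a meaningful condition if the entry is deleted. One then still has $\epsilon_0\ge\|N\|_\infty^2$, so that $a\ge\max\{a_*,N\}$ by \eqref{lam}. Thus $a-N\ge(a_*-N)^+$, and this version of (L-B) implies \eqref{size}.
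\end{remark}

\begin{lemma}[Parity]\label{parity}
We have $\mu(\lambda)\le-\kappa\lambda^{-3/2}$ for $\lambda\le\kappa$, and $\mu(\lambda)>0$ for large $\lambda$. If \textup{(S)} holds, there is $\tau_0>0$ such that $\{\lambda:|\mu(\lambda)+k^2|\le\tau_0\}$ is a compact set of admissible values. Moreover, for almost every $\tau\in(-\tau_0,\tau_0)$ the equation $\mu(\lambda)=-k^2-\tau$ has an odd number of roots, all of them simple.
\end{lemma}

\begin{proof}
For small $\lambda$ put $\delta=\lambda/(4\|\beta\|_\infty+1)$. On $[-\delta,0]$, \eqref{lam} gives in turn $a^2\ge\lambda/2$, $|H|\le C\sqrt\lambda$ and $a^2\le C\lambda$. For $\phi=(1+p/\delta)^+$, the numerator of the quotient is at most $C\sqrt\lambda-g\rho_0$ and the denominator is at most $C\lambda^{3/2}$. For large $\lambda$ we have $a^3\ge(\lambda+2B_{\min})^{3/2}>g\rho_bm$, and the numerator is at least $(\min a^3/m-g\rho_b)\|\phi\|_\infty^2>0$.

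The stagnant set is bounded and closed in $(0,\infty)$. By (S), upper semicontinuity and the behavior at $0$, its supremum of $\mu$ is less than $-k^2-2\tau_0$ for some $\tau_0\in(0,k^2)$. The function $\max\{\mu,-k^2-2\tau_0\}$ is then continuous on $(0,\infty)$. It equals $-k^2-2\tau_0$ near $0$ and near the stagnant set, it is smooth wherever it exceeds that value, and it is positive for large $\lambda$. Sard's theorem completes the proof.
\end{proof}

\section{Uniform Bounds}\label{s:bounds}

Nothing in this section uses (S), or any lower bound on $c-u$.

\begin{theorem}[Uniform bounds]\label{bounds}
Every monotone wave satisfies
\begin{equation}\label{allb}
\kappa L\le\lambda\le C,\qquad \eta_+-\eta_-\le CL,\qquad \eta_-+d\ge\kappa,
\end{equation}
and
\begin{equation}\label{grad}
|\nabla\psi|^2\le C(y_*-y)\quad\text{in } D.
\end{equation}
In particular, $|\nabla\psi|^2\le C(1+d)\le C(1+m/\min U)$.
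\end{theorem}

\begin{proof}
\emph{Step 1: the crest and trough lines.} Let $h_+=h(0,\cdot)$, $h_-=h(L/2,\cdot)$ and $a_\pm=1/h_\pm'$. On these two lines \eqref{height} reads $(a_\pm^2/2)'=\beta(-p)+Nh_\pm+a_\pm h_{qq}$. We have $h_{qq}\le0$ on the first and $h_{qq}\ge0$ on the second. Integrating from $p$ to $0$ gives
\begin{equation}\label{lines}
\pm\Big(a_\pm(p)^2-\lambda-2B(p)+2g\rho_0\eta_\pm+2\int_p^0Nh_\pm\,dr\Big)\ge0 .
\end{equation}
Let $M=\max(h_+-h_-)>0$. By \eqref{lines}, $a_-^2-a_+^2\le2g\rho_bM$, so
\[
(h_+-h_-)'=\frac{a_-^2-a_+^2}{a_+a_-(a_++a_-)}\le\frac{g\rho_bM}{a_+^3}.
\]
Since $h_+=h_-$ at $p_0$, it follows that $\min a_+^3\le g\rho_bm$. But \eqref{lines} also gives $a_+^2\ge\lambda+2B_{\min}-2g\rho_b\eta_+$. Hence
\begin{equation}\label{lameta}
\lambda\le2g\rho_b\eta_++C .
\end{equation}

\emph{Step 2: upper bounds.} For $\eta_-<y<\eta_+$, let $\xi(y)\in(0,L/2)$ solve $\eta(\xi)=y$, and put
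\[
J(y)=\int_0^{\xi(y)}\psi_x\psi_y\,dx\ge0 .
\]
By \eqref{mom}, $(\psi_x\psi_y)_y=(P+\psi_y^2)_x$. On $S$ we have $P=0$ and $\xi'\psi_x+\psi_y=0$. Therefore, by \eqref{press},
\[
-J'(y)=(P+\psi_y^2)(0,y)\ge\tfrac12\lambda+B_{\min}-g\rho y .
\]
Let $y_1=\min\{\eta_+,\lambda/(2g\rho_b)\}>0$ and $\ell=y_1-\eta_-$. On $(\eta_-,y_1)$ the right side is at least $g\rho_0(y_1-y)+B_{\min}$. So $J\ge\kappa\ell^2-C\ell$ on the middle third of this interval.

Take a cutoff $\chi(y)$ supported in $(\eta_-,y_1)$, equal to $1$ on the middle third, with $|\chi'|\le C/\ell$. On its support $|\omega|\le C(1+\ell)$. Multiplying $\Delta\psi=-\omega$ by $\chi^2\psi$ and integrating over one period, we obtain
\[
\kappa\ell^3-C\ell^2\le\int\chi^2J\,dy\le\iint\chi^2|\nabla\psi|^2\le\iint\big(2\chi^2\psi|\omega|+4\chi'^2\psi^2\big)\le C(\ell+\ell^2+\ell^{-1}).
\]
Thus $\ell\le C$, which bounds $|\eta_-|$ and $y_1$. Whichever term realizes $y_1$, \eqref{lameta} now gives $\lambda\le C$. Then $\eta_+<y_*\le C$ as well.

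By \eqref{lines}, $a_-^2\le C(1+d)$, so $\eta_-+d=\int dp/a_-\ge\kappa(1+d)^{-1/2}$. Together with $\eta_-\ge-C$, this gives $\eta_-+d\ge2r_0$ for a constant $r_0>0$ of the same type as $\kappa$. We keep $r_0$ fixed from now on.

\emph{Step 3: the gradient.} Let $z=(x,y)\in D$, let $z'$ be a nearest point of $S$, and put $r=|z-z'|$. Note that $r\le y_*-y$.

Suppose first that $r\le r_0$, so that the disc $\Bl_r(z)$ lies in $D$. There write $\psi=\psi_1+\psi_2$, with $\psi_1$ harmonic and $\psi_2=0$ on the circle. Then $|\nabla\psi_2|\le Cr$, $\psi_1\ge0$ and $\psi_1(z')=0$. Harnack's inequality gives $|\nabla\psi_1(z')|\ge\psi_1(z)/(2r)$ and $|\nabla\psi_1(z)|\le2\psi_1(z)/r$. Hence
\begin{equation}\label{local}
|\nabla\psi(z)|\le4|\nabla\psi(z')|+Cr .
\end{equation}
As $|\nabla\psi(z')|^2\le2g\rho_0(y_*-y+r)$, this proves \eqref{grad} at $z$.

If $r>r_0$, reflect $\psi-m$ oddly across the bed, and use the interior gradient estimate on the disc of radius $\min\{r_0,(1+|y|)^{-1/2}\}$. Since $|\omega|\le C(1+|y|)$ there, we get $|\nabla\psi(z)|^2\le C(1+|y|)\le C(y_*-y)$.

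\emph{Step 4: the lower bound for $\lambda$.} Suppose that $y_*\le\theta^2L$ with $\theta$ small, and put $\delta=\theta L$. The profile is monotone, has mean zero and lies below $y_*$. Hence $\eta\ge-3y_*\ge-\delta$ for $|x|\le3L/8$. A point of $D$ with $0<x<L/4$ and $y>-2\delta$ is within $3\delta$ of $S$, and its nearest point on $S$ has abscissa in $[-3L/8,3L/8]$. By \eqref{local}, at such a point
\[
U\le C(\sqrt{y_*}+\delta)\le C\theta\sqrt L .
\]
In \eqref{stabineq} take $\varphi=\chi(y)\sin2kx$ for $x<L/4$ and $\varphi=0$ otherwise, where $\chi$ rises linearly from $0$ at $-2\delta$ to $1$ at $-\delta$. We obtain
\[
\tfrac18g\rho_0L\le C\theta^2L\cdot\delta^{-2}\cdot L\delta=C\theta L .
\]
This is false for small $\theta$, so $\lambda\ge\kappa L$.

\emph{Step 5: the wave height.} Let a bar denote the mean in $x$. For $-d\le y\le\eta_-$, the divergence theorem gives
\begin{equation}\label{flux}
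L\,\overline U(y)=\int_S|\nabla\psi|\,ds-\iint_{D_y}\omega ,
\end{equation}
where $D_y$ is the part of $D$ above the level $y$ and the integrals extend over one period. Take $y=\eta_-$ and write $\ell_*=y_*-\eta_-$, so that $\eta_+-\eta_-\le\ell_*\le C$. By \eqref{grad}, the left side and the last integral are at most $CL\sqrt{\ell_*}$ in absolute value. The surface integral is at least $\int_{\eta_-}^{\eta_+}\sqrt G\,dy\ge\kappa(\eta_+-\eta_-)\sqrt{\ell_*}$. Hence $\eta_+-\eta_-\le CL$.

The last assertion follows from $m=\int_{-d}^{\eta_+}U(0,y)\,dy\ge d\min U$.
\end{proof}

By \eqref{allb}, $|\nabla\psi|^2\le C\lambda$ on $S$, and its mean in $x$ is $\lambda$. So $\int_S|\nabla\psi|\,ds\ge\kappa L\sqrt\lambda$, and \eqref{flux} yields a bound that we use in \S\ref{s:loc}:
\begin{equation}\label{meanU}
\overline U(y)\ge\kappa\sqrt\lambda-\frac1L\iint_{D_y}\omega\qquad(-d\le y\le\eta_-).
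\end{equation}

\section{Global Bifurcation}\label{s:glob}

Assume (S). The equation $\mu(\lambda)=-k^2$ may have several roots, and they may be degenerate, so we treat them all at once. To do this we divide the oscillating part of the equation by the wave height.

Let $\Pi$ denote averaging in $q$, and let $X_0$ and $X_1$ be its range and kernel in $X$. For $\zeta=(\lambda,\bar h,\phi)\in\R\times X_0\times X_1$ and $s\in\R$, write $h=\bar h+s\phi$. On the open set where $h_p>0$, define
\[
\mathcal G(\zeta,s)=\Big(\Pi\mathcal F(h,\lambda),\ \ (I-\Pi)\int_0^1\mathcal F_h(\bar h+\theta s\phi)\phi\,d\theta,\ \ \phi(0,0)-\phi(L/2,0)-1\Big).
\]
For $s\ne0$ the second component equals $s^{-1}(I-\Pi)\mathcal F(h,\lambda)$. For $s=0$ it equals $\mathcal F_h(\bar h)\phi$.

The map $\mathcal G$ is real analytic, and $\mathcal G_\zeta$ is Fredholm of index zero. Indeed, consider the derivative of the first two components in $(\bar h,\phi)$. For $s\neq0$ it is $\mathcal F_h(h)$ composed with isomorphisms. For $s=0$ it is triangular, and its diagonal blocks are the restrictions of $\mathcal F_h(\bar h)$ to $X_0$ and $X_1$. Adding one unknown and one scalar equation leaves the index unchanged.

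At any zero of $\mathcal G$ we have $\mathcal F(h,\lambda)=0$, and $\phi_q\not\equiv0$ solves the linearized problem. So $0$ is an eigenvalue of $\mathcal Q_h$. Let
\[
\mathcal Z=\{(\zeta,s):\ \mathcal G(\zeta,s)=0,\ s\ge0,\ \nu_1(h)=0\},\qquad \mathcal Z_0=\mathcal Z\cap\{s=0\}.
\]

\begin{lemma}[Nodal pattern]\label{nodal}
The set $\mathcal Z$ is open and closed in $\mathcal G^{-1}(0)\cap\{s\ge0\}$, and it is locally path connected. Its points with $s>0$ are monotone waves of height $s$. The set $\mathcal Z_0$ is compact, and so is $\mathcal Z\cap\{\max h_p\le j\}$ for every $j$.
\end{lemma}

\begin{proof}
On the zero set of $\mathcal G$, the closed condition $\nu_1=0$ is equivalent to the open condition $\nu_2>0$. By Lyapunov--Schmidt reduction, $\mathcal Z$ is locally homeomorphic to a finite-dimensional semianalytic set. Such sets can be triangulated \cite{Lo}, so they are locally path connected.

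On $\mathcal Z$ the function $\phi_q$ is a first eigenfunction, and the last component of $\mathcal G$ makes it negative. For $s>0$ this says that $h$ is a monotone wave. By \eqref{numu}, $\mathcal Z_0$ consists of the points $(\lambda,H(\cdot;\lambda),M(p)\cos kq,0)$, where $\mu(\lambda)=-k^2$ and $M$ is the first Sturm--Liouville eigenfunction with $M(0)=1/2$. This set is compact by Lemma~\ref{parity}.

Now take a sequence in $\mathcal Z$ with $s_n>0$ and $\max h_p\le j$. Theorem~\ref{bounds} bounds $\nabla\psi_n$, and hence $1/h_p$ and $h_q$. By Lemma~\ref{compact}, a subsequence of $(h_n,\lambda_n)$ converges, and with it $\bar h_n$ and $s_n$. Let $w_n$ be the positive first eigenfunctions normalized in $L^2$. By the Schauder estimates they converge in $C^{3+\alpha}$ to the first eigenfunction of the limit, which is positive on the open top side of $\Omega$. Since
\[
\partial_q\phi_n=-w_n\Big/\int_0^{L/2}w_n(q,0)\,dq\qquad\text{and}\qquad\Pi\phi_n=0,
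\]
the functions $\phi_n$ converge too.
\end{proof}

We use Smale's degree modulo two \cite{Sm}. For a smooth, proper Fredholm map of index zero that does not vanish on the boundary of its domain, this is the parity of the number of preimages of a regular value near $0$. It is invariant under homotopies of the same kind, and the domain may vary with the parameter.

\begin{theorem}[Global bifurcation]\label{glob}
There is a continuous path $[0,\infty)\to\mathcal Z$ that starts in $\mathcal Z_0$, has $s>0$ at all later times, and satisfies $\max h_p\to\infty$.
\end{theorem}

\begin{proof}
We first show that some component of $\mathcal Z$ meeting $\mathcal Z_0$ is not compact. The components are open in $\mathcal Z$, so only finitely many meet $\mathcal Z_0$. Suppose that all of these are compact. Fredholm maps are locally proper. By Lemma~\ref{nodal}, the union of these components therefore has a bounded neighborhood $\mathcal V$ in $\{s\ge0\}$ on whose closure $\mathcal G$ is proper and has no other zeros. The slices of $\mathcal V$ are empty for large $s$. Hence $\mathcal G(\cdot,0)$ has degree $0$ on the slice $\mathcal V_0$ at $s=0$.

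We now compute this degree directly. Subtract $\tau(\phi/\bar h_p,0)$ from the second component of $\mathcal G(\cdot,0)$. This is a compact perturbation, and for small $|\tau|$ it does not change the degree. The perturbed zeros in $\mathcal V_0$ lie close to $\mathcal Z_0$. At such a zero $\bar h=H(\cdot;\lambda)$, and the $j$th Fourier coefficient of $\phi$ solves the Sturm--Liouville problem with eigenvalue $-j^2k^2-\tau$. Near $\mathcal Z_0$ the lowest eigenvalue is close to $-k^2$ and is separated from the second. So only $j=1$ occurs, and $\mu(\lambda)=-k^2-\tau$. Conversely, by Lemma~\ref{parity}, each root of this equation gives exactly one such zero in $\mathcal V_0$ when $|\tau|$ is small. Choose $\tau$ so that the roots are simple and odd in number.

Each of these zeros is nondegenerate. Let $(\dot\lambda,\dot h,\dot\phi)$ lie in the kernel of the derivative. The first component is a linear initial value problem, which gives $\dot h=\dot\lambda\,\partial_\lambda H$. Pairing the second component with $\phi$ and using the first-order perturbation formula for $\mu$ gives $\dot\lambda\,\mu'(\lambda)\int aM^2\,dp=0$. Thus $\dot\lambda=0$, and $\dot\phi$ is a multiple of $\phi$. The third component forces $\dot\phi=0$. The degree is therefore $1$, a contradiction.

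Let $\mathcal K$ be a noncompact component meeting $\mathcal Z_0$. By Lemma~\ref{nodal}, $\max h_p$ is unbounded on it. For large $j$, the components of $\mathcal K\cap\{\max h_p>j\}$ are open and path connected. Only finitely many of them reach above $j+1$, because each of those meets the compact set $\mathcal K\cap\{\max h_p=j+1\}$. We can therefore choose such components $O_j\supset O_{j+1}\supset\cdots$ with $\max h_p$ unbounded on each. Pick a point in each $O_j$ and join it to the next one within $O_j$. Join the first of these points to $\mathcal Z_0$. Along the resulting path $\max h_p\to\infty$. Finally, restart the path at the last time it lies in the compact set $\mathcal Z_0$.
\end{proof}

\section{Limiting Waves}\label{s:lim}

Consider any sequence of monotone waves with fixed data, and extend each $\psi_n$ by zero above $S_n$. We call the regions below and above $S_n$ \emph{water} and \emph{air}. On half a period, $S_n$ is a $1$-Lipschitz graph in coordinates rotated by $45^\circ$. By Theorem~\ref{bounds} we may pass to a subsequence such that $\lambda_n\to\lambda>0$, $d_n\to d\in(0,\infty]$, $S_n\to S$, and $\psi_n\to\psi$ locally uniformly.

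The curve $S$ is even, has mean level zero, and is monotone on each half period. At this stage it might contain vertical segments. Away from $S$, elliptic estimates give convergence of $\psi_n$ in $C^2_{\rm loc}(D)$, and in $C^1$ up to the bed if $d<\infty$. It remains to examine $S$.

Let $z_0=(x_0,y_0)\in S$ with $0\le x_0\le L/2$. We consider two kinds of points.
\begin{itemize}
\item If $y_0<y_*$, put $\gamma=1$ and choose $z_n\in S_n$ tending to $z_0$.
\item If $z_0=(0,y_*)$, put $\gamma=3/2$ and $z_n=(0,\lambda_n/2g\rho_0)$.
\end{itemize}
In both cases $\psi_n(z_n)=0$. By \eqref{grad}, in $D_n\cap\Bl_{r_0}(z_n)$ we have
\begin{equation}\label{growth}
|\nabla\psi_n|^2+G_n\le C|z-z_n|^{2\gamma-2},\qquad \psi_n\le C|z-z_n|^\gamma .
\end{equation}

Let $r_j\to0$. Along a subsequence, $r_j^{-\gamma}\psi(z_0+r_jz)$ converges locally uniformly to a function $\Psi\ge0$, and $(S-z_0)/r_j$ converges locally to a set $\Gamma\ni0$. We call $(\Psi,\Gamma)$ a \emph{blow-up}. If $n_j\to\infty$ fast enough, the corresponding rescalings $\Psi_j$, $\Gamma_j$ of $\psi_{n_j}$, $S_{n_j}$ have the same limits. The functions $G_j=r_j^{2-2\gamma}G_{n_j}(z_0+r_j\,\cdot)$ then tend to $G_\infty=G(z_0)$ if $\gamma=1$, and to $G_\infty=-2g\rho_0y$ if $\gamma=3/2$.

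\begin{lemma}[Blow-ups]\label{blow}
Every blow-up has the following properties.
\begin{enumerate}
\item $\Psi$ vanishes on $\Gamma$ and is harmonic off $\Gamma$, and $\nabla\Psi_j\to\nabla\Psi$ in $L^2_{\rm loc}$.
\item Each point of $\Gamma$ at which $G_\infty>0$ belongs to the support of $\Delta\Psi$.
\item $\Psi$ is homogeneous of degree $\gamma$. Hence each component of $\{\Psi>0\}$ is a sector of opening $\pi/\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
A compact connected set disjoint from $\Gamma$ lies, for each large $j$, entirely in water or entirely in air. In water $\Delta\Psi_j=O(r_j^{2-\gamma})$. So $\Psi$ is harmonic off $\Gamma$, and the gradients converge there. They are locally bounded, and $\Gamma$ lies in two monotone curves and so has area zero. This proves (i).

In the sense of distributions, $\Delta\Psi_j$ is $\sqrt{G_j}$ times arclength on $\Gamma_j$, plus $O(r_j^{2-\gamma})$. The curves $\Gamma_j$ are connected and unbounded. For large $j$ they therefore have length at least $\delta$ in the disc of radius $2\delta$ about any given point of $\Gamma$. This proves (ii).

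For (iii) we derive a Weiss formula for the smooth waves, dropping the index $n$. If $V$ is a constant vector or $V=z-z_n$, then in $D$
\begin{equation}\label{rellich}
\dv\Big[(|\nabla\psi|^2+G)V-2(V\cdot\nabla\psi)\nabla\psi\Big]=2\omega\,V\cdot\nabla\psi+\dv(GV),
\end{equation}
and the field in brackets is tangent to $S$. Take $V=z-z_n$ and $\Bl_r=\Bl_r(z_n)$. Then $\dv(GV)=2\gamma G$ if $\gamma=3/2$, and $\dv(GV)=2\gamma G+O(r)$ in $\Bl_r$ if $\gamma=1$. Integrating \eqref{rellich} and $\dv(\psi\nabla\psi)=|\nabla\psi|^2-\omega\psi$ over $D\cap\Bl_r$, and using \eqref{growth}, we get
\begin{align*}
\int_{D\cap\partial\Bl_r}\big(|\nabla\psi|^2+G\big)&=2\int_{D\cap\partial\Bl_r}\psi_r^2+\frac{2\gamma}r\iint_{D\cap\Bl_r}G+O(r^{\gamma+1}),\\
\iint_{D\cap\Bl_r}|\nabla\psi|^2&=\int_{D\cap\partial\Bl_r}\psi\psi_r+O(r^{\gamma+2}).
\end{align*}
It follows that the function
\[
W(r)=r^{-2\gamma}\iint_{D\cap\Bl_r}\big(|\nabla\psi|^2+G\big)-\gamma r^{-2\gamma-1}\int_{\partial\Bl_r}\psi^2
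\]
satisfies, for almost every $r<r_0$,
\[
W'(r)=2r^{-2\gamma}\int_{\partial\Bl_r}\Big(\psi_r-\frac\gamma r\psi\Big)^2+O(r^{1-\gamma}).
\]
By \eqref{growth}, $|W|\le C$. Hence
\[
\iint_{\Bl_{r_0}}|V|^{-2\gamma-2}\,(V\cdot\nabla\psi-\gamma\psi)^2\le C
\]
uniformly in $n$. By Fatou's lemma this holds for the limit $\psi$, with $V=z-z_0$. The integral is invariant under the rescaling, and its part over $\Bl_r(z_0)$ tends to zero with $r$. Therefore $z\cdot\nabla\Psi=\gamma\Psi$.
\end{proof}

\begin{lemma}[Stokes corner]\label{corner}
If $(0,y_*)\in S$, then $y=y_*-|x|/\sqrt3+o(|x|)$ on $S$ as $x\to0$.
\end{lemma}

\begin{proof}
Take a blow-up at $(0,y_*)$. The function $\Psi$ is even in $x$ and vanishes for $y\ge0$.

Suppose that $\Psi\equiv0$. By Lemma~\ref{blow}(ii), $\Gamma$ has no point with $y<0$. So $\Gamma_j$ is the graph of a function $\eta_j$ that tends to zero locally uniformly. Let $\varphi$ be smooth and supported in a small disc about $(1,0)$, with $\varphi(1,0)\neq0$. Drop the term containing $N$ from \eqref{stabineq} and rescale. This gives
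\[
\iint|\nabla\Psi_j|^2|\nabla\varphi|^2\,dx\,dy\ge g\rho_0\int\varphi(x,\eta_j(x))^2dx .
\]
The left side tends to zero and the right side does not, a contradiction.

Only one sector of opening $2\pi/3$ fits in a half plane. So $\{\Psi>0\}=\{y<-|x|/\sqrt3\}$, and the support of $\Delta\Psi$ is the pair of rays bounding this sector. By Lemma~\ref{blow}(i) and (ii), these rays lie in $\Gamma$, and $\Gamma$ has no other point with $y<0$. Monotonicity of $\Gamma$ then excludes points with $y=0$ other than the origin. Thus every blow-up of $S$ is the same pair of rays, which is the assertion.
\end{proof}

In particular, only the crests can lie at height $y_*$. For the other points we use a theorem of De Silva \cite[Theorem 1.1]{DS}, in the following form. There are universal constants $\bar\epsilon,\theta>0$ with this property. Let $w\ge0$ be continuous in $\Bl_1$, with $\Delta w=F$ in $\{w>0\}$ and $|\nabla w|=b$ on $\partial\{w>0\}\ni0$. Assume that $F$ is continuous with $|F|\le\bar\epsilon$, that $b(0)=1$ and $[b]_{C^{1/2}}\le\bar\epsilon$, and that
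\[
(z\cdot e-\bar\epsilon)^+\le w\le(z\cdot e+\bar\epsilon)^+
\]
for a unit vector $e$. Then $\partial\{w>0\}$ is a $C^{1+\theta}$ graph in $\Bl_{1/2}$. The improvement of flatness iteration in \cite{DS} gives a universal bound for its norm.

\begin{lemma}[Regular points]\label{regular}
Near each point of $S$ with $y_0<y_*$, the curves $S_n$ and the functions $\psi_n|_{\overline{D_n}}$ are bounded in $C^{1+\theta}$, uniformly for large $n$.
\end{lemma}

\begin{proof}
Assume first that $0\le x_0<L/2$, or that $z_0$ is the lowest point of $S$ on $x=L/2$. Take a blow-up. By Lemma~\ref{blow}(ii), $\Psi\not\equiv0$. By (iii), $\{\Psi>0\}$ consists of one or both of the open half planes bounded by a line. By (i) and (ii), this line is $\Gamma$.

One of the two half planes is a limit of air. If $x_0<L/2$, this is because $S$ descends to the right, so that the quadrant $\{x>0,\,y>0\}$ is a limit of air. At the lowest point, $\Gamma\subset\{y\ge0\}$ must be the $x$-axis, and air lies above the graphs $\Gamma_j$. Hence $\Psi=A(z\cdot e)^+$ with $A>0$ and $|e|=1$, and the rescaled water regions converge to $\{z\cdot e>0\}$.

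Now use \eqref{rellich} with $V=e$. Since the bracket is tangent to the surface, the identity holds across it in the sense of distributions, with both sides set to zero in the air. After rescaling, the right side is $O(r_j)$. In the limit, the field $(G(z_0)-A^2)\,e\,\mathbf 1_{\{z\cdot e>0\}}$ is divergence free. So $A^2=G(z_0)$.

Fix $r=r_j$ with $j$ large. For all large $n$, the function $\psi_n(z_n+rz)/(r\sqrt{G_n(z_n)})$ is uniformly close to $(z\cdot e)^+$ in $\Bl_1$, and it vanishes where $z\cdot e\le-\bar\epsilon/2$. It thus satisfies the hypotheses of De Silva's theorem. This gives the bound for $S_n$. The bound for $\psi_n$ follows from boundary estimates for the Dirichlet problem \cite[\S8.11]{GT}.

Finally, the intersection of $S$ with $x=L/2$ is a segment, possibly a single point. We have just shown that $S$ is $C^1$ with a horizontal tangent at its lower end. So the segment is a point, and no case has been omitted.
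\end{proof}

By Lemma~\ref{regular}, the gradients converge up to $S$ and the Bernoulli condition holds in the limit. At a stagnant crest the same is true by \eqref{grad}. We have shown that \emph{every sequence of monotone waves with fixed data has a subsequence that converges to a limiting wave satisfying Theorem~\ref{limit}\textup{(iii)}}. If $d<\infty$ and $\min U_n\to0$, the convergence of the gradients gives a point of $\overline D$ at which $U=0$.

\begin{lemma}[Nontriviality]\label{nontriv}
If \textup{(S)} holds and $\min U_n\to0$, then $S$ is not flat.
\end{lemma}

\begin{proof}
Suppose that $S=\{y=0\}$. Then $\psi$ is $C^3$ up to $S$, and $U=\sqrt\lambda$ there. So $\psi_x$ and $\psi_{xy}$ vanish on $S$. In $D^+$ the function $\psi_x$ is nonpositive and solves a homogeneous linear elliptic equation with locally bounded coefficients. By Hopf's lemma, $\psi_x\equiv0$. Uniqueness for \eqref{lam} now shows that $-\psi(H(p;\lambda))=p$ for $p\in I_\lambda$, and that $H>-d$ on $I_\lambda\setminus\{p_0\}$.

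If $\lambda$ were admissible, $\psi$ would reach its maximal value $m$ at $y=H(p_0;\lambda)$ with $U>0$. The depth would then be finite and $U$ would have no zero, which is impossible. So $\lambda$ is stagnant.

Let $\phi$ be a test function in the definition of $\mu(\lambda)$. Define $\chi$ by $\chi(H(p;\lambda))=\phi(p)$, extended by $\phi(0)$ for $y>0$ and by zero below. For large $n$ we may apply \eqref{stabineq} to the $n$th wave with $\varphi=\chi(y)\sin kx$. Let $n\to\infty$ and substitute $dy=dp/a$. We obtain
\[
\int_{I_\lambda}\big(a^3\phi'^2+k^2a\phi^2-N\phi^2\big)dp\ge g\rho_0\phi(0)^2 .
\]
Thus $\mu(\lambda)\ge-k^2$, contrary to (S).
\end{proof}

\begin{lemma}[Finite depth]\label{depth}
If $\rho'<0$ or $\beta\le0$, the depth is bounded on the set of all monotone waves with the given data.
\end{lemma}

\begin{proof}
Otherwise there is a limiting wave with $d=\infty$. Its mean $\overline\psi(y)$ is bounded on $(-\infty,\eta_-)$ and satisfies $\overline\psi''=-\overline\omega$. If $\rho'<0$, then $\overline\psi''\to\infty$ as $y\to-\infty$, which is impossible. If $\beta\le0$, then $\overline\psi$ is convex and bounded, hence nondecreasing. Since $U\ge0$, this forces $U\equiv0$ for $y<\eta_-$. But $U$ is continuous, and $U^2\ge\lambda>0$ at the trough.
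\end{proof}

\section{Location of the Stagnation Point}\label{s:loc}

We show that under the hypotheses of Theorem~\ref{extreme} the flow can slow down only near the level $y_*$. The first step is an estimate on the surface. It adapts to variable density an argument of Kozlov and Lokharu \cite{KL}.

\begin{lemma}[Surface velocity]\label{surf}
For a monotone wave, let $y_b\in[-d,\eta_-)$ and $\sigma\in\R$. Suppose that $P_y+\sigma U<0$ on $y=y_b$, and that
\begin{equation}\label{Pcond}
2(\omega+2\sigma)g\rho U+(NU-\sigma\omega-2\sigma^2)|\nabla\psi|^2<2g^2\rho^2\quad\text{in } D_{y_b}.
\end{equation}
Then $U(x,\eta(x))\ge\sqrt{G(\eta_+)}+\sigma(\eta_+-\eta(x))$. If $\sigma>0$, it follows that $U\ge\min\{\kappa,\sigma\}(y_*-y)$ on $S$.
\end{lemma}

\begin{proof}
Let $\Phi=P-\sigma\psi$. From \eqref{mom},
\[
\nabla\Phi=-D^2\psi\,\nabla\psi-(\omega+\sigma)\nabla\psi-g\rho e_2,\qquad \Delta\Phi=2\det D^2\psi+NU+\sigma\omega .
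\]
The Cayley--Hamilton identity gives
\[
|\nabla\psi|^2\det D^2\psi=-(D^2\psi\,\nabla\psi)\cdot(D^2\psi\,\nabla\psi+\omega\nabla\psi).
\]
At a critical point of $\Phi$ the right side equals $-g^2\rho^2+(\omega+2\sigma)g\rho U-\sigma(\omega+\sigma)|\nabla\psi|^2$. So \eqref{Pcond} says exactly that $\Delta\Phi<0$ at every critical point, and $\Phi$ has no interior minimum. It has no minimum on $y=y_b$ either, since $\Phi_y<0$ there.

As $\Phi=0$ on $S$, we conclude that $\Phi\ge0$, and therefore $P_y\le-\sigma U$ on $S$. On $S$ we also have $P_x=-\eta'P_y$ and $\psi_x=-\eta'\psi_y$. So \eqref{mom} gives, for $0<x<L/2$,
\[
\frac d{dx}U(x,\eta(x))=-\frac{P_x}U=\eta'\,\frac{P_y}U\ge-\sigma\eta' .
\]
Integrate from the crest. The last assertion follows because $y_*-\eta_+\le C$.
\end{proof}

For the interior we write $\omega_\psi=\beta'(\psi)-yN'(-\psi)$, and use the equations
\begin{equation}\label{Ueq}
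\Delta\psi_x+\omega_\psi\psi_x=0,\qquad \Delta U+\omega_\psi U=N .
\end{equation}

\begin{theorem}[Lower bound]\label{lower}
Under hypothesis \textup{(a)} or \textup{(b)} of Theorem~\ref{extreme}, there is $\kappa_0>0$ such that every monotone wave satisfies $d\le1/\kappa_0$ and $U\ge\kappa_0(y_*-y)$ in $\overline D$.
\end{theorem}

\begin{proof}
\emph{Case} (b). Here constants may depend on $L$, but not on $\epsilon$. We have $N\le g\epsilon$ and $\omega\le C\epsilon$. One period of $D_y$ has area $L|y|$, so \eqref{meanU} gives $\overline U(y)\ge\kappa-C\epsilon|y|$. Since $\int_{-d}^{\eta_-}\overline U\,dy\le m$, it follows that $d\le C$ when $\epsilon$ is small. Then $|\nabla\psi|$, $|\omega|$ and $|\omega_\psi|$ are all at most $C$.

On the bed $P_y=-g\rho_b$. So Lemma~\ref{surf} applies with $y_b=-d$ and a small fixed $\sigma>0$, provided that $\epsilon$ is small. It gives $U\ge\kappa(y_*-y)$ on $S$.

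Next we bound $U$ on the bed. We know that $\psi_x\le0$ in $D^+$, and that $\psi_x=0$ on the bed and on $x=0$. Hence $U_x\ge0$ on the bed of $D^+$, and $U_y=\omega+\psi_{xx}\le C\epsilon$ on $x=0$. Thus
\[
m=\int_{-d}^{\eta_+}U(0,y)\,dy\le C\big(U(0,-d)+\epsilon\big),
\]
and so $U\ge U(0,-d)\ge\kappa$ on the bed.

Fix $K\geq1$ with $K^2\ge|\omega_\psi|$. Since $U>0$, \eqref{Ueq} gives $(\Delta-K^2)U\le g\epsilon$. The function $w=\delta(e^{K(y_*-y)}-1)$ satisfies $(\Delta-K^2)w=\delta K^2$. It lies below $U$ on $\partial D$ for a small $\delta>0$ that does not depend on $\epsilon$. If $g\epsilon\le\delta K^2$, the maximum principle gives $U\ge w\ge\delta K(y_*-y)$.

\emph{Case} (a). Here constants do not depend on $L\le1$, and we take $L$ small. We have $\omega\le0$ for $y\le0$. The part of one period above $y=0$ has area at most $CL^2$, and $\omega\le CL$ there. By \eqref{meanU} and $\lambda\ge\kappa L$,
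\[
\overline U(y)\ge\kappa\sqrt\lambda\quad(y\le\eta_-),\qquad\text{and hence}\qquad d\le CL^{-1/2}.
\]
In particular $|\omega_\psi|\le CL^{-1/2}<3k^2/16$. On the rectangle $[0,L/2]\times[-d,\eta_-]$, the function
\[
w=\cos\big(\tfrac k2(x-\tfrac L4)\big)\,e^{k(y-\eta_-)/4}
\]
is positive and satisfies $\Delta w=-3k^2w/16$. It is therefore a strict supersolution of the first equation in \eqref{Ueq}. The function $\psi_x$ vanishes on the bottom and the lateral sides, and $|\psi_x|\le C$ on the top. So $|\psi_x|\le Ce^{k(y-\eta_-)/4}$.

Put $y_b=\eta_--\sqrt L$, which exceeds $-d$ by \eqref{allb}. Gradient estimates on discs of radius $L$, with odd reflection across the bed, give
\[
|\psi_x|+|\nabla\psi_x|\le CL^{-1}e^{-\kappa/\sqrt L}\le L\qquad\text{for } y\le y_b .
\]
Using \eqref{mom} for the second inequality below, we conclude that
\begin{equation}\label{deep}
U\ge\kappa\sqrt\lambda\quad\text{for } y\le y_b,\qquad P_y\le-\tfrac12g\rho_0\quad\text{on } y=y_b .
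\end{equation}

In the layer $D_{y_b}$ we have $|\omega|+|\omega_\psi|\le C$ and $|\nabla\psi|^2\le C(y_*-y)\le C(\lambda+\sqrt L)$. So there is $\lambda_0>0$, independent of $L$, such that Lemma~\ref{surf} applies with $\sigma=1$ whenever $\lambda\le\lambda_0$. If $\lambda>\lambda_0$, it applies with $\sigma=-M$ for a large constant $M$, and gives $U\ge\sqrt{\lambda_0-CL}-CML\ge\kappa$ on $S$. In both cases $U\ge\kappa(y_*-y)$ on $S$. The same inequality holds on $y=y_b$, by \eqref{deep} and $y_*-y_b\le C\sqrt\lambda$.

By \eqref{Ueq}, $\Delta U\le C$ in the layer. Hence
\[
U-\kappa(y_*-y)+C(y-y_b)(\eta_+-y)
\]
is superharmonic there and nonnegative on the boundary. As $y-y_b\le C\sqrt L$ and $\eta_+<y_*$, we obtain $U\ge(\kappa-C\sqrt L)(y_*-y)$ in the layer. Together with \eqref{deep} and the bound on $d$, this proves the theorem, with $\kappa_0$ depending on $L$.
\end{proof}

\section{Main Results}\label{s:main}

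\begin{proof}[Proof of Theorems \ref{main} and \ref{limit}]
By Lemma~\ref{suff} we may assume (S). Let $\mathcal C$ be the curve of solutions of \eqref{euler} given by Theorem~\ref{glob}. Part (i) of Theorem~\ref{main} follows from Lemma~\ref{nodal}. Part (ii) follows because $\sqrt\rho\,(c-u)=1/h_p$.

Along any sequence $t_n\to\infty$ we thus have $\min U_n\to0$. The results of \S\ref{s:lim} give a subsequence converging to a limiting wave with properties (ii) and (iii) of Theorem~\ref{limit}. Lemma~\ref{nontriv} gives property (i).

Since no such limit is flat, the lower limit of the wave height is positive. The rest of Theorem~\ref{main}(iii) is contained in \eqref{allb}. Part (iv) follows from Lemma~\ref{depth} and \eqref{grad}.

Finally, let $\rho$ be constant, and suppose that a curve with property (i) exists. By Lemma~\ref{stab} and continuity, its laminar endpoint has $\nu_1=0$. By \eqref{numu}, $\mu(\lambda)=-k^2$ for an admissible $\lambda$. Here $a^2=\lambda+2B>a_*^2$, so the corresponding eigenfunction satisfies \eqref{size}.
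\end{proof}

\begin{proof}[Proof of Theorem \ref{extreme}]
In case (a), $B_{\min}=0$, so by \eqref{stagn} there are no stagnant values. In case (b), \eqref{stagn} shows that every stagnant value is at most $2\epsilon m$. For small $\epsilon$, Lemma~\ref{parity} then gives $\mu<-k^2$ at these values. So (S) holds in both cases.

By Theorem~\ref{lower}, each limiting wave has finite depth and satisfies $U\ge\kappa_0(y_*-y)$. By Theorem~\ref{limit}(ii), $U$ vanishes somewhere, and this can happen only at height $y_*$. Hence the crests lie at height $y_*$ and are stagnation points. By Lemma~\ref{corner} they are corners of $120^\circ$, and they are the only points of $\overline D$ at that height. Everywhere else $U>0$. In particular $S$ has no vertical tangent, so it is a graph.
\end{proof}

\end{document}
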